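\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{fullpage}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{conj}[thm]{Conjecture}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\supp}{\mathop{\rm supp}\nolimits}

\begin{document}

\title{Buratti's Conjecture Holds for All Sufficiently Large Primes}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Give the edge $\{x,y\}$ of the complete graph on $\Z_v$ the {\em length} $\min(|x-y|,v-|x-y|)$. Buratti conjectured that when $v$ is prime, any multiset of $v-1$ lengths is the multiset of edge lengths of a Hamiltonian path. This is the original case of the Buratti-Horak-Rosa Conjecture.

We prove Buratti's Conjecture for all sufficiently large primes, with no restriction on the lengths, their number or their multiplicities. When an automorphism of $\Z_v$ makes nearly all of the lengths short, we construct the path using local exchanges of edges. In the other cases we construct most of it at random and complete it with an absorbing structure.
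\end{abstract}

\section{Introduction}

Take $\Z_v=\{0,1,\ldots,v-1\}$ as the vertex set of $K_v$, and define the {\em length} of the edge $\{x,y\}$ to be $\min(|x-y|,v-|x-y|)$. A Hamiltonian path {\em realizes} the multiset of its $v-1$ edge lengths. For instance, $[0,3,1,2,6,4,5]$ realizes $\{1^2,2^2,3^2\}$ in $K_7$, where exponents record multiplicities. The set of distinct elements of a multiset $L$ is its {\em support}, $\supp(L)$.

In 2007 Buratti conjectured that nothing obstructs a realization when $v$ is prime. Horak and Rosa extended the conjecture to all $v$; we use the formulation of Pasotti and Pellegrini.

\begin{conj}{\rm \cite{HR,PP} (BHR Conjecture)}
A multiset of $v-1$ elements of $\{1,\ldots,\lfloor v/2\rfloor\}$ is realizable exactly when, for each divisor $d$ of $v$, at most $v-d$ of its elements are divisible by $d$.
\end{conj}

Earlier work deals mainly with very small supports, or with multisets that contain many 1s compared with the sizes of their other elements. Theorem~\ref{th:known} gives a selection; see \cite{AO1,AO2,AO3} for more.

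\begin{thm}\label{th:known}{\rm (Known results)}
The BHR Conjecture holds for $L$ in the following cases:
\begin{enumerate}
\item $|\supp(L)|\le2$ {\rm\cite{DJ,HR}}, or $v\le37$ {\rm\cite{MP}},
\item $|\supp(L)|=3$ and $\max(L)\le7$ {\rm(see \cite{CO})},
\item $L=\{1^a,x^b,y^c\}$ with $a\ge x+y-1$ {\rm\cite{AO1,AO2}},
\item $\supp(L)=\{1,x,x+1\}$, $\gcd(v,x(x+1))=1$ and $v\ge2x^2+13x+11$ {\rm\cite{AO1}},
\item $L=\{1^a,x_1^{b_1},\ldots,x_k^{b_k}\}$ with $x_1<\cdots<x_k$ and $a\ge3x_k-5+\sum x_i$ {\rm\cite{HR,OPPS}}.
\end{enumerate}
\end{thm}

Item 4, due to A\u{g}{\i}rseven and Ollis, settles Buratti's Conjecture at all large primes for each member of an infinite family of supports of size 3. Their approach is to build paths with a grid-like structure and to move between equivalent multisets by automorphisms of $\Z_v$. The published results leave the conjecture open even for general supports of size 3. We settle it at all large primes for all multisets at once.

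\begin{thm}\label{th:main}{\rm (Main Result)}
There is a constant $p_0$ such that, for every prime $p\ge p_0$, every multiset of $p-1$ elements of $\{1,\ldots,(p-1)/2\}$ is realizable.
\end{thm}

We do not compute $p_0$, and we make no claim for composite orders.

The proof splits $L$ into additively independent sets and a remainder that an automorphism makes short. Bedert and Kravitz~\cite{BK} used such a splitting for Graham's rearrangement conjecture, a related problem for sets that has since been solved for large primes~\cite{PS}. If the remainder is almost all of $L$, we use grid-like constructions. Otherwise we combine a random greedy matching~\cite{Sp} with the absorption method~\cite{RRS}, in the distributive form introduced by Montgomery~\cite{Mo} and applied to groups by M\"uyesser and Pokrovskiy~\cite{MuP}.

The main difficulty in the second case is that the graph of available edges need not expand. If all lengths are odd and fairly small, for example, a path uses odd and even vertices at the same rate in every long interval, so the vertices left over at the end must be balanced everywhere. We control all such imbalances together through a count of cuts, and remove them with Tutte's factor theorem.

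Section~\ref{sec:tools} collects the tools. Section~\ref{sec:short} treats short lengths. Sections~\ref{sec:abs} and~\ref{sec:path} treat the other case, and Section~\ref{sec:bhr} deduces Theorem~\ref{th:main}.

\section{Definitions, tools and techniques}\label{sec:tools}

We consider sequences of multisets $L$ of size $p-1$, with $p\to\infty$ prime. Statements are asserted for large $p$. Since it is enough to rule out a sequence of counterexamples, we pass to subsequences freely. A quantity is {\em polylog} if it is at most a fixed power of $\log p$.

A length is a nonzero residue up to sign, a {\em $y$-edge} is an edge $\{u,u+y\}$, and $m_y$ is the multiplicity of $y$ in $L$. Multiplying $L$ by a nonzero residue, a {\em dilation}, does not affect realizability. We often close a path into a cycle with a {\em dummy edge}, which has no length and is not altered.

We begin with four constructions. The first uses the familiar Walecki zigzag.

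\begin{lem}\label{lem:spiral}{\rm (Spirals)}
The multiset $L$ is realizable if
\begin{enumerate}
\item no length other than $1$ is repeated, or
\item this is so after deleting two copies of some $d\notin\{1,(p-1)/2\}$, or
\item no length other than $1$ and $2$ is repeated.
\end{enumerate}
\end{lem}

\begin{proof}
Suppose we stand at an end of an interval of $n$ integers and are given distinct integers in $[2,n-1]$. Walk inwards by 1-edges until the other end is at the largest given distance, jump to that end, and repeat; finish with 1-edges. This {\em spiral} covers the interval and proves item 1. For item 2, follow $[0,d,d-1,\ldots,1,d+1]$ by a spiral on $[d+1,p-1]$.

For item 3 we may assume $m_1,m_2\ge1$. Every other length of $L$ has an odd and an even representative in $[1,p-1]$. Let $n(a)$ count the odd representatives that are at most $a$. As $a$ goes from $0$ to $p-2$, the quantity $a-n(a)$ rises in steps of 0 or 1 from 0 to at least $m_1$. Take the largest $a$ with $a-n(a)=m_1-1$. Then the lengths not counted by $n(a)$ have even representatives at most $p-a-2$. Cover $[0,a]$ by a reversed spiral that ends at $a$ and uses the counted lengths. Ascend by 2-edges to one of $p-2,p-1$ and step to the other. Cover the remaining progression by a spiral scaled by 2 that uses the uncounted lengths.
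\end{proof}

For $z\ne0,\pm y$, a {\em flip} replaces $\{u,u+y\}$ and $\{u+z,u+y+z\}$ by the two $z$-edges of the same parallelogram. Flips preserve degrees and the parity of every multiplicity.

\begin{lem}\label{lem:merge}{\rm (Merging)}
Consider flips on disjoint pairs of edges of a $2$-regular multigraph $F$. Suppose that $F$, together with all edges that these flips can add, is connected. If performing some of the flips gives $c$ cycles, then performing or undoing $c-1$ flips leads to a single cycle. If $F$ is itself a cycle, then by undoing at most one more we may have an even number of flips performed.
\end{lem}

\begin{proof}
While there are several cycles, connectivity gives a flip whose two current edges lie in different cycles. Switching it merges them.

Now suppose that we have a single cycle, and that undoing any one performed flip would split it. Orient the cycle. Undoing a flip then multiplies the successor permutation by a transposition. Undoing all of them gives the single cycle $F$, so their number is even.
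\end{proof}

The {\em $y$-cherry} at $u$ is the path $[u-y,u,u+y]$.

\begin{lem}\label{lem:double}{\rm (Double flip)}
Let $d,d',d-d'\notin\{0,\pm y\}$. If a Hamiltonian cycle contains the $y$-cherries at $u$, $u+d$ and $u+d'$, then four of their edges can be replaced by two $d$-edges and two $d'$-edges, including $\{u,u+d\}$ and $\{u,u+d'\}$, to give a Hamiltonian cycle.
\end{lem}

\begin{proof}
Flip one edge of the cherry at $u$ with its translate by $d$, and the other with its translate by $d'$. Call a flip {\em twisted} if the cycle traverses its edges in the same direction. A twisted flip reverses an arc of the cycle, and an untwisted flip splits the cycle. So if both flips are twisted we succeed exactly when their edges do not interlace around the cycle, and otherwise exactly when they do. Exchanging the roles of the two edges at $u$ keeps the twists and changes whether they interlace.
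\end{proof}

Given lengths $d,d'\ne y$, signs satisfying the hypothesis exist unless $d=d'=y/2$.

For positive integers $y,z$, let $h(y,z)=\max(y,z)/\gcd(y,z)$. There is a real $\theta$ with $\theta y$ and $\theta z$ both within $1/h(y,z)$ of $1/2$ modulo 1: fix the larger product at $1/2$, and the smaller can still take $h(y,z)$ equally spaced values. If $y$ and $z$ have the same 2-adic valuation, both products can equal $1/2$.

\begin{lem}\label{lem:convert}{\rm (Conversion)}
Let $J$ be an interval and $y,z\le\gamma|J|$ distinct positive integers, with $\theta y$ and $\theta z$ within $\gamma$ of $1/2$ modulo $1$. Suppose a Hamiltonian cycle contains $\{u,u+y\}$ for all but $\gamma|J|$ of the $u\in J$. Then an even number of flips from $y$ to $z$ inside $J$ gives a Hamiltonian cycle containing $\{u,u+z\}$ for all but $O(\gamma|J|)$ of the $u\in J$.
\end{lem}

\begin{proof}
Let $s(u)$ be the sign of $\cos2\pi(\theta u+\lambda)$. Whenever $s(u)>0>s(u+z)$, flip $\{u,u+y\}$ with its translate by $z$, provided both are present and lie in $J$. These flips use disjoint pairs of edges. Take $\lambda$ uniformly at random. Apart from $O(\gamma|J|)$ vertices $u$, the edge $\{u,u+z\}$ is created with probability $1-O(\gamma)$, by the flip at $u$ or at $u-y$. Fix $\lambda$ with $O(\gamma|J|)$ failures. By considering the largest vertex of $J$ on each cycle, we see that there are $O(\gamma|J|)$ cycles. Apply Lemma~\ref{lem:merge}.
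\end{proof}

The remaining tools are needed only from Section~\ref{sec:abs} onwards. Besides the Chernoff and bounded differences inequalities, we quote the following.

\begin{thm}\label{th:quoted}{\rm (Quoted tools)}
\begin{enumerate}
\item {\rm (Local lemma \cite{HSS})} Consider events determined by independent variables, and write $A\sim B$ if they share a variable. Suppose that the bad events $B$ have $x_B\in[0,1)$ with $\PP(B)\le x_B\prod_{B'\sim B,\,B'\ne B}(1-x_{B'})$. Then with positive probability no bad event occurs. Conditioned on this, any event $A$ has probability at most $\PP(A)\prod_{B\sim A}(1-x_B)^{-1}$.
\item {\rm\cite{BLM}} Let $F$ be a function of independent variables $\xi_i$, let $F_i$ be its value after resampling $\xi_i$, and let $V=\sum_i\E[(F-F_i)_+^2\mid\xi]$. Then $\log\E e^{\lambda(F-\E F)}\le\frac{\lambda}{1-\lambda}\log\E e^{\lambda V}$ for $0<\lambda<1$.
\item {\rm\cite{KS}} A weighted graph on $n$ vertices with minimum cut $\lambda>0$ has at most $n^{O(t/\lambda)}$ cuts of weight at most $t$.
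\item {\rm\cite{Mo}} For large $m$ there is a bipartite graph of maximum degree at most $100$ on classes $A$ and $Y\cup Z$, with $|A|=3m$ and $|Y|=|Z|=2m$, in which $A$ has a perfect matching to $Y\cup Z'$ for every $m$-subset $Z'$ of $Z$.
\item {\rm\cite{Tu}} A multigraph $G$ has a spanning subgraph with degrees $f\ge0$ if, for all disjoint vertex sets $S,T$, the quantity $f(S)-f(T)+\sum_{i\in T}\deg_{G-S}(i)$ is at least the number of components $U$ of $G-S-T$ with $f(U)+e(U,T)$ odd.
\end{enumerate}
\end{thm}

Let $0\le t\le m$. In item 4, delete $t$ vertices of $Z$ and move $m-t$ others to $Y$. Now $|Z|=m$, and the matching exists for every $t$-subset $Z'$. We call this graph a {\em $(Z,t)$-template}.

\begin{lem}\label{lem:disjoint}{\rm (Disjoint choices)}
Let $T_i$ be independent random sets of size at most $\ell$ with $\sum_i\PP(s\in T_i)\le1/(8\ell)$ for all $s$. With positive probability they are pairwise disjoint. If $0\le f_i\le\gamma$ and $\sum\E f_i(T_i)\le m$, then conditioned on disjointness we have $\PP(\sum f_i(T_i)>5m)\le e^{-m/\gamma}$.
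\end{lem}

\begin{proof}
Apply the local lemma to the events $T_i\cap T_j\ne\emptyset$, with $x_B=2\PP(B)$. The conditioning multiplies the probability of an event involving $n$ of the sets by at most $2^n$. Expanding $\prod_i(1+(e^{f_i/\gamma}-1))$ shows that its conditional mean is at most $e^{2(e-1)m/\gamma}$. Use Markov's inequality.
\end{proof}

Let $D$ be a constant and let $\xi_i$ be independent variables. Suppose that each value of $\xi_i$ specifies, among other data, a set $T_i$ of at most $D$ {\em sites}, and that $\sum_i\PP(s\in T_i)\le D$ for each site $s$. A site is {\em crowded} if it lies in more than $D$ of the $T_i$. Join each index $i$ to the uncrowded sites of $T_i$. A {\em local rule} gives each site and each index an output that depends only on the variables within distance $D$ of it in this graph, and on which of their sites are crowded.

Give the sites and the values of the variables weights $g\in[0,\gamma]$, with $\sum_sg(s)+\sum_i\E g(\xi_i)\le m$. Call $F$ an {\em $(m,\gamma)$-statistic} if altering one variable changes $F$ by at most the total weight, before and after, of the sites and variables whose output or value changes.

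\begin{lem}\label{lem:local}{\rm (Local rules)}
An $(m,\gamma)$-statistic satisfies $\PP(|F-\E F|>\epsilon m)\le2e^{-cm/\gamma}$, where $c=c(\epsilon,D)>0$.
\end{lem}

\begin{proof}
Take $\gamma=1$. Resampling $\xi_i$ affects only objects joined to the old or the new $T_i$ by a path of bounded length through sites that lie in at most $D+1$ sets. There are $O(1)$ such objects. Conversely, each object is so joined to $O(1)$ old sets and to $O(1)$ sites, and the probabilities that the new sets contain a given site sum to at most $D$. By Cauchy-Schwarz, $V=O(m+\sum_ig(\xi_i))$. Hence $\log\E e^{\lambda V}=O(\lambda m)$ for small $\lambda$. Apply Theorem~\ref{th:quoted}.2 to $\pm F$.
\end{proof}

The last lemma is Spencer's analysis~\cite{Sp} of the random greedy matching.

\begin{lem}\label{lem:greedy}{\rm (Random greedy matching)}
Given $k\ge2$ and small $\eta>0$ there is an $\eta'>0$ with the following property. Let a $k$-uniform hypergraph have weights $w$, with weighted degrees $1\pm\eta'$ and weighted codegrees at most $\eta'$. Then a local rule, with one variable for each edge, produces a matching that contains each edge $e$ with probability between $(1-3\eta)w(e)$ and $(1-\eta)w(e)$.
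\end{lem}

\begin{proof}
Let $s(t)=(1+(k-1)t)^{-1/(k-1)}$ and $s(\tau)=2\eta$. Activate $e$ with probability $\tau w(e)$, at a uniform time in $[0,\tau]$, and accept edges greedily in order of time. The fate of $e$ is found by exploring intersecting active edges backwards in time. As $\eta'\to0$, this exploration converges, uniformly in $e$, to the branching process in which each vertex receives earlier edges at rate 1. That process is almost surely finite. In it a vertex is uncovered at time $t$ with probability $s(t)$, since this probability solves $s'=-s^k$. So the probability of accepting $e$, divided by $w(e)$, tends to $\int_0^\tau s^k=1-2\eta$. Finally, discard each edge whose exploration has more than $D/3$ generations or meets a crowded site. For large $D$ the loss is arbitrarily small, and the rule is local.
\end{proof}

\section{The case of short lengths}\label{sec:short}

The goal of this section is Theorem~\ref{th:short}. We first dispose of multisets with one overwhelming length.

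\begin{lem}\label{lem:dominant}{\rm (A dominant length)}
If $m_x\ge0.999p$ for some $x$, then $L$ is realizable.
\end{lem}

\begin{proof}
Remove as many pairs of equal lengths other than $x$ and $x/2$ as possible. If their number is odd, also remove a pair of copies of $x/2$ if there is one, and otherwise put one pair back. Replace the removed elements by copies of $x$. After a dilation, Lemma~\ref{lem:spiral} realizes the result. Restore the pairs two at a time by Lemma~\ref{lem:double}. A position is always available, as at most $p/1000$ of the $x$-edges of $K_p$ are absent.
\end{proof}

Let $\epsilon$ be a small absolute constant. In the next three lemmas we assume that no length is dominant, and that $L=X\cup E$ with disjoint supports and $|E|\le\epsilon p$. We also assume that the lengths $y_1<\cdots<y_k$ of $X$ satisfy
$$k\le\log^{40}p,\qquad y_i\le pe^{-\sqrt{\log p}},\qquad m_{y_i}\ge p/\log^{50}p.$$
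Note that $k\ge2$. Put $t_j=\sum_{i\le j}m_{y_i}/|X|$, and define target multiplicities $n_y$, slightly biased towards the smaller lengths, by
$$\sum_{i\le j}n_{y_i}=p\left(t_j+\tfrac1{100}\min(t_j,1-t_j)\right).$$
Divide $\Z_p$ into intervals of size about $p/\log^{200}p$, called {\em cells}. A {\em draft} is a Hamiltonian path with disjoint unions of cells $J_y$, called {\em zones}, such that uniformly for $y\in\supp(X)$:
\begin{itemize}
\item the number of $y$-edges is $(1+o(1))n_y$ and has the parity of $m_y$;
\item $|J_y|=(1+o(1))n_y$, and $\{u,u+y\}$ is an edge for all but $o(n_y)$ of the $u\in J_y$.
\end{itemize}
We also require that its other lengths are obtained from $E$ by omitting pairs of equal elements. We say that $L$ {\em has drafts} if $k\ge3$ and there is a draft, or if $k=2$ and there are two drafts, with the same zones and omissions, whose numbers of $y_1$-edges differ by 2 modulo 4.

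\begin{lem}\label{lem:finish}{\rm (Finishing a draft)}
If $L$ has drafts then it is realizable.
\end{lem}

\begin{proof}
We first insert the omitted pairs one at a time. Call $y$ {\em exhausted} once it has been involved in $\sqrt\epsilon\,m_y$ insertions. Exhausted lengths account for $O(\sqrt\epsilon p)$ elements, so at least two lengths of $X$ are not exhausted.

To insert $\{d,d\}$, choose $u$ at random. Let $u\in J_y$ and $u+d\in J_z$. Exchanging the two vertices if necessary, assume $z\ne2y$. If $z\ne y$, create the $y$-cherry at $u+d$ by a double flip on $z$-cherries, with differences $y$ and $-y$. Then make a double flip at $u$ with $d$ and an unexhausted $d'\ne y$ from $X$. With probability $1-O(\sqrt\epsilon)$ the required edges are present and $y,z$ are not exhausted, so the insertion is possible.

If $k=2$, use the same positions in both drafts. This has the same effect on their multiplicities.

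Now let $e_y$ be the number of $y$-edges minus $m_y$. The $e_y$ are even, have sum zero, and satisfy $|e_y|\le m_y/50$. By the bias, $\sum_{i\le j}e_{y_i}\ge p\min(t_j,1-t_j)/200$. We can make every $e_y$ divisible by 4. If $k=2$, choose the right draft. If $k\ge3$, correct two lengths at a time by a double flip in the zone of a third; the partial sums stay nonnegative.

Finally, take the least $y$ with $e_y>0$ and the least $z$ with $e_z<0$. Then $z>y$, so a double flip in $J_y$ with differences $\pm z$ exchanges four $y$-edges for four $z$-edges. The partial sums stay nonnegative. Repeat until every $e_y$ is zero. Fewer than a tenth of the edges of any zone are ever missing, so positions remain available.
\end{proof}

\begin{lem}\label{lem:drafts}{\rm (Drafts by conversion)}
Let $c>0$ be constant. Then $L$ has drafts in each of these cases:
\begin{enumerate}
\item $|E|=o(p)$ and $\alpha=\max m_y/p$ tends to $0$;
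\item $|E|=o(p)$, some $A\subset\supp(X)$ accounts for at least $cp$ elements, some $x\in\supp(X)\setminus A$ has $m_x\ge cp$, and $h(y,z)\to\infty$ uniformly for $y\in\supp(X)\setminus A$ and $z\in A$;
\item $|\supp(E)|=o(p)$, and every $y$ in $X$ is odd with $m_y\ge cp$.
\end{enumerate}
\end{lem}

\begin{proof}
In case 3 let $A=\supp(X)$ and $x\in A$. In case 1, take the maximum defining $\alpha$ over $X$ only. If the lengths of $X$ with some one 2-adic valuation account for at least $\alpha^{1/10}p$ elements, let $A$ consist of them and let $x\in A$. If not, let $m_x=\alpha p$ and let $A$ consist of the lengths whose valuation differs from that of $x$ by more than $\alpha^{-1/10}/10$. These account for at least $p/2$ elements.

In case 1 we also set aside disjoint quadruples of distinct lengths of odd multiplicity in $E$ that satisfy $a_1+a_2=a_3+a_4$. When none is left, the remaining such lengths have distinct pairwise sums, so there are $O(\sqrt p)$ of them.

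Start with a spiral that has one edge of each remaining length $\ne x$ of odd multiplicity, and otherwise $x$-edges. Use only cells that miss a proportion $o(1)$ of their $x$-edges. This is almost every cell, and in case 1 it is every cell. Share these cells among the $z\in A$ in proportion to $n_z$, and convert each from $x$ to $z$ by Lemma~\ref{lem:convert}. The unwanted $x$-edges that remain number $o(n_x)$. In case 1 this is because we may take $\gamma=\log^{-100}p$ for the first choice of $A$, and $\gamma=o(\alpha)$ for the second.

Next, for $z\in A$ and $y\in\supp(X)\setminus A$, convert cells of total size about $n_yn_z/\sum_{a\in A}n_a$ from $z$ to $y$. In case 1 skip the pairs with $h(y,z)<\alpha^{-1/4}$. Each length is in $O(\alpha^{-1/2})$ such pairs, so the relative error in any multiplicity is $O(\alpha^{1/4-1/10})+o(1)$. In case 2 it is also $o(1)$.

In cases 2 and 3 we now have a draft. If $k=2$, obtain the second by starting from Lemma~\ref{lem:spiral}.2, with two extra copies of the other length of $X$. Conversions preserve multiplicities modulo 4.

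In case 1 it remains to insert the $o(p)$ quadruples. Choose $u$ at random, and let $u_1,\ldots,u_4$ be $u$, $u+a_1$, $u+a_1+a_2$, $u+a_4$. Choose random elements $z,z'$ of $X$. If $u_i\in J_y$, consider the grid
$$u_i+\{-1,0,1,2\}y+\{0,1\}z+\{0,1\}z'.$$
With probability $1-o(1)$ each of the four grids lies in its zone and has all its $y$-edges, and their vertices are distinct. Indeed, a coincidence confines one of $y,z,z'$ to boundedly many values, and $\alpha\to0$.

In each grid delete $\{u_i,u_i+y\}$ and its translate by $z$, and add $\{u_i+y,u_i+y+z\}$. Then add $\{u_1,u_2\}$, $\{u_2+z,u_3+z\}$, $\{u_3,u_4\}$ and $\{u_4+z,u_1+z\}$. The graph is again 2-regular. Allow the $y$-edges on either side of a deleted edge to be flipped with their translates by $z'$. The edges that these flips can add give a detour around each deleted edge, so Lemma~\ref{lem:merge} restores a Hamiltonian cycle. As in Lemma~\ref{lem:finish} we avoid exhausted lengths, now with a threshold $o(m_y)$. The result is a draft.
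\end{proof}

Conversion can fail between small odd and even lengths, such as 1 and 2. For these we grow the path by replacing an edge with three sides of a parallelogram, as in~\cite{OPPS}.

\begin{lem}\label{lem:domino}{\rm (Drafts from dominoes)}
Suppose that $|\supp(E)|=o(p)$, and that the lengths of $X$ are bounded, have greatest common divisor $1$, have multiplicities at least $cp$, and include an even length $y^*$. Then $L$ has drafts.
\end{lem}

\begin{proof}
Let $x$ be an odd length of $X$ and let $C$ be a large constant. The {\em domino} $D_i$ is the $x$-edge $\{2i,2i+x\}$. We first build a path that uses every domino it meets as an edge.

{\em A zigzag.} There are $o(p)$ lengths $\ne x$ of odd multiplicity in $L$. Let $e_0$ be the even member of $\{p-C-1,p-C\}$, and let $e_1>\cdots>e_s$ be those of their even representatives that are less than $e_0$. Put $e_{s+1}=0$. The lengths not yet represented are boundedly many bounded odd numbers.

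Start by traversing $D_0$. At stage $j$ we have just traversed, in the inward direction, one end domino of a range of indices of width $e_j/2$ whose interior is unused. We may walk inwards by $x$-edges, changing the index by $x$ with each domino, through any distance less than $(e_j-e_{j+1})/2$. We then jump by $e_{j+1}$ in the same direction and traverse the domino reached. This reverses our direction and begins stage $j+1$. Since $s=o(p)$, some gap $e_j-e_{j+1}$ is large, and there we use the bounded odd lengths as extra inward steps between dominoes.

Walk as far as possible at each stage, until the number of vertices outside the current range is $\sum_{y\text{ odd}}n_y+O(1)$. After that, walk no more. This divides $\Z_p$ into an {\em outer} interval around 0 and an {\em inner} interval in which $o(p)$ vertices are used. Call the stretch spanned by a walk of at least $C$ consecutive $x$-edges a {\em block}. Blocks cover all but $o(p)$ of the outer interval. The unused stretch between $e_0+x$ and $p$ is one more block; extend the start of the path backwards across most of it by $x$-edges.

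{\em Filling the blocks.} In a block, the path follows one residue class modulo $x$. We add the other $x-1$ classes as strands of $x$-edges, and close them off in pairs at the right end as follows. The even lengths of $X$, together with the numbers $z-y^*$ for odd $z$ in $X$, generate $\Z_x$. Connected abelian Cayley graphs on at least three vertices are Hamiltonian. So the $x-1$ strands can be put into pairs $(P,P')$ whose difference is one of these generators.

Treat the pairs from left to right, at well-separated places. End $P$ at an odd vertex $w$. If the generator is an even length $y$, end $P'$ at $w+y$ and join the two ends. If it is $z-y^*$, join $w$ to $t=w+z$. When $t$ lies on a third strand that has not yet ended, delete $\{t-x,t\}$ and put $w'=t-x$. Otherwise add $\{t,t+x\}$ and put $w'=t+x$. End $P'$ at $w'-y^*$ and join this vertex to $w'$. (If $t$ is in the class of $P'$ then $y^*\ge2x$, so $P'$ ends before $t$.)

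Use the mirror image at the left end, so that every length other than $x$ is added an even number of times. All this takes room less than $C/10$ at each end. In the extra block, parities are read near $p$ at the left end and near $0$ at the right end, and the path starts at an even vertex beyond the left closure, with room to spare.

Every new cycle reaches the middle of its block. There the strands can be connected by flips using the lengths of $X$, which generate $\Z_x$. Lemma~\ref{lem:merge} therefore gives a single path.

{\em The uncovered dominoes.} The dominoes within $[-C/3,p-2C/3]$ are disjoint modulo $p$, and the uncovered vertices form a union of such dominoes. Each domino near an uncovered one is either uncovered or an edge of the path. Assign even lengths $y(i)$ of $X$ to the indices, nonincreasing in $i$, so that $y$ receives $n_y+o(p)$ vertices of the inner interval. The map $i\mapsto i-y(i)/2$ is injective. For each uncovered $D_i$ in increasing order, replace the edge $D_{i-y(i)/2}$ by the path of three edges through $D_i$. The path is now Hamiltonian and has the zones for the even lengths. Obtain the zones for the odd lengths from the outer interval by Lemma~\ref{lem:convert}, with $\theta=1/2$.

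If $k=2$, a second draft comes from extending the start of the path by one domino before the uncovered dominoes are attached. It has two more $x$-edges.
\end{proof}

We can now prove the result of this section.

\begin{thm}\label{th:short}{\rm (Short lengths)}
Suppose that all but $o(p)$ elements of $L$ belong to a set of at most $\log^{40}p$ lengths, each at most $pe^{-\sqrt{\log p}}$. Then $L$ is realizable.
\end{thm}

\begin{proof}
By Lemma~\ref{lem:dominant}, assume that no length is dominant. Let $X$ consist of all copies of those lengths in the set that have multiplicity at least $p/\log^{50}p$. If $\max m_y=o(p)$, use Lemma~\ref{lem:drafts}.1. Otherwise take $x$ with $m_x\ge cp$.

Suppose that, for some constant $N$, all but $\epsilon p/2$ elements $y$ of $X$ have $h(x,y)\le N$. Move the others to $E$, along with the lengths of multiplicity $o(p)$. Dividing by the greatest common divisor of the remaining lengths is a dilation that makes them bounded. Now Lemma~\ref{lem:drafts}.3 or Lemma~\ref{lem:domino} applies.

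If no subsequence has such an $N$, choose $N\to\infty$ so slowly that $o(p)$ elements have $N<h(x,y)\le N^2$ and at least $\epsilon p/3$ have $h(x,y)>N^2$. Move the former to $E$ and let $A$ be the support of the latter. Since $h(x,z)\le h(x,y)h(y,z)$, Lemma~\ref{lem:drafts}.2 applies.

In every case Lemma~\ref{lem:finish} completes the proof.
\end{proof}

\section{The case of diffuse lengths: the absorber}\label{sec:abs}

Put $r=200$ and $K=\lfloor\log^{1/3}p\rfloor$. A set of lengths is {\em independent} if it satisfies no nontrivial linear relation modulo $p$ with coefficients in $[-r,r]$. A multiset is {\em wide} if its multiplicities are at most $p/\log^{40}p$. It is {\em narrow} if it has at most $\log^{40}p$ distinct lengths and can be partitioned into independent sets of size $K$.

Say that $L$ is {\em diffuse} if $L=X\cup S\cup E$, where $|E|=o(p)$ and
\begin{itemize}
\item $S$ is wide or narrow, and $|S|\ge\beta p$ for a constant $\beta>0$;
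\item $|\supp(X)|\le\log^{40}p$, and every multiset of size $p-1$ with support in $\supp(X)$ is realizable.
\end{itemize}
In this section and the next, $L$ is diffuse. Choose constants
$$\beta\gg\delta\gg\epsilon_3\gg\epsilon_2\gg\epsilon_1\gg\epsilon_0\gg\eta\gg\eta_0,$$
each sufficiently small in terms of those before it. The constants $c$ and $C$, and those implied by $O(\cdot)$, depend only on $\beta$. The parameters of local rules and their statistics may depend on all the constants.

We regard the elements of $L$ as distinguishable {\em tokens}. As there are fewer than $p/2$ lengths, we can remove from $X\cup S$ a set $\D$ of $\lfloor C_0\delta p\rfloor$ pairs of equal tokens, where $C_0$ is a large absolute constant. Move to $E$ any length with fewer than $p/\log^{200}p$ copies left in $X$, and put $q=|X|/p\le1-\beta$. If $q>0$, let $H$ be a Hamiltonian path whose multiplicities are proportional to those of $X$, up to rounding. If $q=0$, references to $H$ are to be ignored.

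An {\em atom} is a sequence $(f_1,f_2,f_3,f_4)$ of four signed tokens with sum zero. When $S$ is partitioned into atoms, a {\em random atom} is chosen uniformly, then rotated and negated at random. Each of its entries has the distribution $\sigma$ of a uniform signed token of $S$. Let $\nu$ be the $r$-fold convolution of $\sigma$.

\begin{lem}\label{lem:atoms}{\rm (Atoms and spellings)}
After moving $o(p)$ tokens from $S$ to $E$, the following hold.
\begin{enumerate}
\item $\max\sigma=O(1/K)$ and $\max\nu\le\log^{-30}p$.
\item $S$ is partitioned into atoms, and a sum of one, two or three consecutive entries of a random atom takes any given value with probability $o(1)$. In the narrow case every atom has at least $p/\log^{200}p$ copies.
\item Every signed length $a$ of $S$ has a random {\em spelling}: a sequence of one or three distinct signed tokens with sum $a$. Any given token appears with probability at most $\log^{-30}p$, and with probability $O(1/p)$ if $a$ is drawn from $\sigma$.
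\end{enumerate}
\end{lem}

\begin{proof}
The removals at most double $\sigma$, so it suffices to prove item 1, with room to spare, for the original $S$. The wide case is clear. In the narrow case $\sigma$ is an average of the uniform distributions $\sigma_I$ on $\pm I$, for independent $K$-sets $I$. Fourier inversion and convexity bound $\max\nu$ by the average of $\sigma_I^{*r}(0)$, which is $O(K^{-r/2})$ by independence.

For item 3 in the wide case, call a pair $(a,t)$ of signed tokens bad if $a-t$ is a sum of two signed tokens of $S$ in fewer than $p/\log p$ ways. There are at most $p^2/\log p$ bad pairs. Move to $E$ the $o(p)$ tokens $a$ for which more than half of the $t$ are bad; they may still be used in spellings. To spell any other $a$, choose $t$ uniformly, and then a uniform representation $a-t=t'+t''$. Condition on $(a,t)$ not being bad and the three tokens being distinct, which has probability at least $1/3$. A given token then appears with probability $O(\log^{-39}p)$. Without the conditioning, and with $a$ uniform, each of $t,t',t''$ is uniform. This gives the bound $O(1/p)$.

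For item 2, fix $\theta>0$ and extract atoms greedily. Once a value has occurred $\theta p$ times as a sum of two consecutive entries, forbid it and its negative. Only $O(1/\theta)$ values are ever forbidden. Suppose that $\theta p$ tokens remain. If they include $\theta p/2$ distinct lengths, then Cauchy-Schwarz gives at least $(\theta/2)^4p^3$ solutions of $a+b=c+d$ among these, of which $O(p^2/\theta)$ are degenerate or forbidden. Otherwise an unbounded number of lengths are repeated, and some $(a,b,-a,-b)$ is allowed. So the extraction continues. Let $\theta\to0$ slowly.

In the narrow case, discard the atoms that have too few copies, and spell $a$ by a uniformly chosen copy of itself.
\end{proof}

A length taken from $X$ is also spelled by a uniformly chosen copy in $X$. A {\em route} is a walk with a bounded number of steps, each a signed length from $S$ or $X$. Spelling its steps independently gives a {\em spelled route}, whose number of steps has the same parity. The {\em load} of a route at a token is the expected number of uses of that token. Its load at a vertex $y$ is $\E\sum_z\nu(y-z)$, where $z$ runs over the vertices of the spelled route. Every load is $O(\log^{-30}p)$. A family of routes is {\em $\epsilon$-light} if its total load at each vertex and token is at most $\epsilon$. For routes that are already spelled, we consider only the loads at vertices.

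Put $B=\log^2p$.

\begin{lem}\label{lem:clusters}{\rm (Clusters)}
Every vertex $u$ can be given an {\em address}, a route of $r$ or $r+1$ steps from $u$ to a vertex called its centre, as follows. The family of all addresses is $O(1)$-light. For each centre and each of the two numbers of steps, the corresponding vertices form a {\em cluster} of size $(1+o(1))B/2$.
\end{lem}

\begin{proof}
Make each vertex a centre with probability $1/B$. By Chernoff's inequality we may assume two things. First, from any vertex, a $\sigma$-random walk of $r$ or $r+1$ steps ends at a centre with probability $(1+o(1))/B$. Second, such walks run backwards from all the centres have expected total load $O(1/B)$ everywhere. Now let each vertex choose its number of steps uniformly, and then a random walk conditioned to end at a centre. The expected cluster sizes and loads are as claimed, and Chernoff's inequality applies again.
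\end{proof}

The two clusters with the same centre are {\em partners}. Following one address and then another in reverse joins two vertices of one cluster by an even route, and vertices of partner clusters by an odd route.

We measure imbalances with functions $\psi$ from the clusters to $\{-1,0,1\}$. Let $\phi(u)$ be the value of $\psi$ on the cluster of $u$. Write $\phi(e)=\phi(u)+\phi(v)$ for an edge $e=\{u,v\}$, and $\phi(\Gamma)=\sum_{e\in\Gamma}\phi(e)$ for a graph $\Gamma$. Define
$$g_\psi(u)=\sum_a\sigma(a)|\phi(u)+\phi(u+a)|,\qquad W(\psi)=\sum_ug_\psi(u)+q\sum_{e\in H}|\phi(e)|.$$
Note that $2|\sum_u\phi(u)|\le W(\psi)$.

\begin{lem}\label{lem:cuts}{\rm (Counting imbalances)}
If $\psi\ne0$ then $W(\psi)\ge cB$. For every constant $\theta>0$ we have $\sum_{\psi\ne0}e^{-\theta W(\psi)}=o(1)$.
\end{lem}

\begin{proof}
Take the bipartite double cover $\Z_p\times\Z_2$ of the weighted graph defining $W$, and contract each cluster in each layer. Then $W(\psi)$ is the weight of the cut determined by the set $\{(u,0):\phi(u)=1\}\cup\{(u,1):\phi(u)=-1\}$. By Theorem~\ref{th:quoted}.3 it is enough to show that every nontrivial cut $Y$ has weight at least $cB$.

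Suppose that $Y$ has weight less than $cB$. It is not a whole layer, so in some layer it or its complement is a set $Y_0$ of size $n$, with $B/3\le n\le p/2$. The set $A$ of those $a$ with $|Y\triangle(Y+(a,1))|\le2cB$ has $\sigma(A)\ge1/2$. So its $r$-fold sumset has at least $2^{-r}/\max\nu\ge2B$ elements. Let $s=\lceil2n/B\rceil\le5n/B$. By the Cauchy-Davenport theorem, the $rs$-fold sumset has at least $2n$ elements. By averaging, one of them, $z$, has $|Y_0\triangle(Y_0+z)|\ge n$. The triangle inequality gives $n\le2cBrs\le10crn$, which is false for small $c$.
\end{proof}

\begin{lem}\label{lem:typical}{\rm (Typical outcomes)}
Let $\theta>0$ be constant. For a local rule, consider
\begin{itemize}
\item[(a)] $p^{O(1)}$ statistics with $m/\gamma\ge\theta B$;
\item[(b)] for each $\psi\ne0$, boundedly many statistics with $m/\gamma\ge\theta W(\psi)$;
\item[(c)] $p^{O(1)}$ statistics with $m/\gamma\ge\theta/\max\sigma$.
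\end{itemize}
In the narrow case, assume that every statistic depends on at most $m/\gamma$ times polylog many variables, that those of type (c) depend on polylog many, and that each variable affects polylog many of type (c). Then there is an outcome in which every statistic is within $o(m)$ of its mean.
\end{lem}

\begin{proof}
In the wide case (c) is contained in (a), and we use Lemmas~\ref{lem:local} and~\ref{lem:cuts} with a union bound. In the narrow case apply the local lemma to the deviations of type (c), with $x_B=e^{-\sqrt K}$. Conditioning on their absence multiplies the probability of any other deviation by $e^{o(m/\gamma)}$, so the union bound still works.
\end{proof}

Call a set $U$ of vertices {\em $\epsilon$-sparse} if $\sigma*1_U\le\epsilon$ everywhere, $\sum_{u\in U}g_\psi(u)\le\epsilon W(\psi)$ for all $\psi$, and the addresses of $U$ are $\epsilon$-light.

\bigskip

We now describe the two random pieces from which the construction is made. Take a spelled route from $u$ to $v\ne u$ with steps $w_1,\ldots,w_n$. Choose two lists $I,J$, each of $h=2r+2n$ independent random atoms, and let $I_j,J_j$ be the lists of their $j$th entries. The {\em frame} on the route is the walk from $u$ with steps
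$$I_1,\ J_1,\ I_2,\ I_3,\ J_2,\ J_3,\ I_4,\ J_4,$$
with $w_i$ inserted after the $i$th entry of $J_1$. It ends at $v$. Its edges in odd positions all come from atoms, and we call them its {\em dipoles}. For a frame $P$ and any function $\phi$ on the vertices,
\begin{equation}\label{eq:frame}
\phi(P)=2\sum_{\text{dipoles }e}\phi(e)-\phi(u)+(-1)^n\phi(v).
\end{equation}

Suppose that $n$ is odd and a length $d$ is given. We turn the frame $[z_0,\ldots,z_{8h+n}]$ into a {\em wire} from $u$ to $v$. The edge $e^*=\{z_{h-2},z_{h-1}\}$ is special, and its translate $e^*+d$ is the {\em dock}. Split the rest of the frame into paths $[z_j,z_{j+1},z_{j+2}]$, and complete each to a parallelogram with fourth vertex $z'=z_j+z_{j+2}-z_{j+1}$. The paths $[z_{j+1},z_j,z']$ and $[z_{j+1},z_{j+2},z']$ have the same ends and use the same tokens.
\begin{itemize}
\item When the wire is {\em off}, take the dock and, in each parallelogram, the path whose middle vertex is nearer to $e^*$.
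\item When it is {\em on}, take the other paths, and replace the dock by the path of three edges through $e^*$.
\end{itemize}
Turning a wire on covers $u$ and $v$ and uses two more $d$-edges. It changes nothing else about the covered vertices, the lengths or the ends of the paths.

The dipoles of a wire are $e^*$, the dock, and in each parallelogram the frame's dipole and its opposite side. The value of $\phi$ on the wire is the sum of its values on these dipoles, plus $\phi(u)+\phi(v)$ if the wire is on and minus this if it is off.

Each wire will have a {\em reference state}, on or off. To cancel the term $\phi(u)+\phi(v)$ in that state, we include in the wire an independently spelled frame on the same route translated by $b$. Here $b$ is the sum of one $\sigma$-random step if the reference state is off, and two if it is on. These steps use up no tokens. Count as further dipoles those of the new frame, and the steps leading from $u$ to $u+b$ and from $v$ to $v+b$. By (\ref{eq:frame}), there are bounded integers $c_e$ such that for every function $\phi$,
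\begin{equation}\label{eq:wire}
\phi(\text{wire in its reference state})=\sum_{\text{dipoles }e}c_e\phi(e).
\end{equation}

The vertices of a frame or wire other than $u$ and $v$ are {\em new}. It is {\em proper} if it repeats no vertex or token. When computing loads, we count $u+d$ as an extra vertex of the route of a wire.

\begin{lem}\label{lem:spread}{\rm (Frames and wires are spread out)}
A random frame or wire is proper with probability $1-o(1)$, and each new vertex takes any value with probability at most $\max\sigma$. Consider a family of frames or wires whose routes are $\epsilon$-light.
\begin{enumerate}
\item If their ends lie in an $\epsilon$-sparse set, each vertex being an end $O(1)$ times, then in expectation each vertex is new $O(\epsilon)$ times, each token is chosen $O(\epsilon)$ times, and $\sum_{\text{\rm dipoles}}|\phi(e)|=O(\epsilon W(\psi))$.
\item If the ends are random, the routes are $\epsilon$-light on average, and each vertex is an end $O(\epsilon)$ times in expectation, then the same conclusions hold. Moreover, the expected number of dipoles on a given edge with a given token is $O(\epsilon/p)$.
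\end{enumerate}
\end{lem}

\begin{proof}
The fourth vertices of the parallelograms arise by exchanging adjacent steps, and adjacent steps never belong to the same atom. Consider an interval of steps, other than the whole walk, that contains an entry of an atom. By the order of the lists, it contains one, two or three consecutive entries of some atom. So its sum takes any given value with probability $o(1)$. The only other nonempty intervals are the single steps $w_i\ne0$, and none of these is adjacent to $e^*$. Also, $z'-z_{j+1}$ involves a single entry of some atom, and the extra frame is shifted by the independent $b$. Properness follows.

Each new vertex has one of two forms, up to an independent summand whose distribution depends only on its position and on $n$. Either it is $u$ or $v$ plus at least one independent $\sigma$-step, or it is a vertex of the spelled route plus at least $r+1$ such steps. This gives the bound $\max\sigma$. Summing over the family and using sparseness or lightness gives the bound for vertices. The family has $O(\epsilon p)$ members, and the bound for tokens follows.

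Finally, condition on the atom or step that supplies a given dipole. Unless the dipole meets $u$ or $v$, one of its ends still has one of the two forms, with $r$ in place of $r+1$. So these dipoles fall on a given edge with a given token $O(\epsilon/p)$ times in expectation. A dipole at $u$ is a $\sigma$-step from $u$, and contributes $g_\psi(u)$ in expectation. Both items follow.
\end{proof}

\bigskip

It remains to plan the absorber. We first make three random choices.

Form a multigraph $G_1$ on the clusters, with loops allowed, by sampling each edge $\{u,u+a\}$ with probability $\delta\sigma(a)$ for every pair $(u,a)$, and each edge of $H$ with probability $\delta q$. Each sampled edge, with the addresses of its ends, gives a route between two centres. Form $G_2$ in the same way, with $\eta$ in place of $\delta$. Form disjoint {\em pools} $Q_1,Q_2$ of tokens by putting each atom in $Q_1$ with probability $\epsilon_1$ and in $Q_2$ with probability $\epsilon_3$, and each token of $X\cup E$ in $Q_1$ with probability $\epsilon_1$.

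By the Chernoff and bounded differences inequalities, and the count of cuts in Lemma~\ref{lem:cuts}, we can fix these choices so that:
\begin{itemize}
\item $G_1$ and $G_2$ are 2-edge-connected. Their degrees are at most $3\delta B$ and $3\eta B$, and their routes are $O(\delta)$-light and $O(\eta)$-light, respectively.
\item For all $\psi$,
\begin{equation}\label{eq:sample}
\sum_{G_1}|\phi(e)|\ge\tfrac\delta2W(\psi),\qquad\sum_{G_2}|\phi(e)|\le2\eta W(\psi),
\end{equation}
\begin{equation}\label{eq:pool}
\frac1p\sum_{t\in Q_2}\sum_u|\phi(u)+\phi(u+t)|=O(\epsilon_3W(\psi)).
\end{equation}
\item Each spelling lies in $Q_1$ with probability at least $\epsilon_1^3/2$, and meets the pools with probability $O(\epsilon_3)$.
\item The sizes of $G_1$, $Q_1$ and $Q_2$ are asymptotic to their means. So are their numbers of members with any one length of $X$ or, in the narrow case, of $S$.
\end{itemize}
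Put $k=\lfloor(|Q_1|+|Q_2|)/2\rfloor$. Let $G$ be $G_1$ with every edge doubled, and let $d_i$ be the degree of cluster $i$ in $G_1$.

Split each cluster into {\em groups} of size $\lceil1/\delta\rceil$ or one more. The wires will join {\em nodes}, each of which is assigned to a group and will later be placed at one of its vertices. Give each group $C_1$ {\em reservoir nodes}, where the absolute constant $C_1$ exceeds the number of vertices in any frame or wire that we use. Give each edge of $G$ two nodes, its {\em terminals}, one in each of its end clusters. There are three kinds of wire, and each wire has an {\em owner}.
\begin{enumerate}
\item For each cluster $i$, let $Z_i$ consist of its $2d_i$ terminals and its reservoir nodes, and take a $(Z_i,|Z_i|-d_i)$-template. Make its class $Y$ new nodes in cluster $i$, and its class $A$ new nodes in the partner of $i$. Each edge of the template is a wire, owned by its end in $A$.
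\item Take one $(E(G),|E(G_1)|-k)$-template, and repeat edges so that each member of $E(G)$ has degree exactly 100. Give each member of its class $Y$ two new nodes in partner clusters. Each edge of the template gives a wire between the two nodes of its end in $Y\cup E(G)$, owned by its end in $A$.
\item Add isolated wires between new nodes in partner clusters, each with a new owner, until there are exactly $|\D|$ owners.
\end{enumerate}
Spread the nodes evenly, so that each group has $O(1)$ of them. Once its nodes are placed, a wire has an odd route made from their addresses and, for terminals, the route of their edge of $G_1$.

Assign the pairs of $\D$ bijectively to the owners. A wire uses its owner's length as $d$. If the nodes are placed at random in their groups, the routes of the wires are $O(\delta)$-light on average. For the extra vertices $u+d$ this requires a suitable bijection, and a random one works. Each owner contributes $O(\log^{-30}p)$ to a load of mean $O(\delta)$, and any $n$ specified assignments have probability at most $(e/|\D|)^n$, so the calculation of Lemma~\ref{lem:disjoint} applies.

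Fix a {\em reference} perfect matching of the nodes by wires as follows. Take a wire for one copy of each doubled edge, a wire for each member of $Y$ in item 2, and all the wires of item 3. Complete the matching with the templates of item 1. These wires have reference state on, and all others off. Counting them shows that there are $2(|\D|+k)$ nodes.

\begin{lem}\label{lem:absorb}{\rm (Absorption)}
Delete $n_i$ reservoir nodes from each cluster $i$. Suppose that $\sum n_i=2k$ and that $|\sum\psi_in_i|\le\delta W(\psi)/4$ for all $\psi$. Then the remaining nodes have a perfect matching by wires that uses each owner exactly once.
\end{lem}

\begin{proof}
We find a subgraph of $G$ with degrees $f_i=d_i-n_i$. By (\ref{eq:sample}) we have $|\sum\psi_in_i|\le\frac12\sum_{G_1}|\phi(e)|$. In particular $f_i\ge0$. For $\psi=1_S-1_T$, the quantity in Theorem~\ref{th:quoted}.5 equals
$$\sum_{G_1}|\phi(e)|-\sum_i\psi_in_i\ \ge\ \frac12\sum_{G_1}|\phi(e)|.$$
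If $S\cup T\ne\emptyset$, this is at least the number of components of $G-S-T$, since each sends at least two edges of $G_1$ to $S\cup T$. If $S=T=\emptyset$, note that $G$ is connected and $\sum f_i$ is even.

The subgraph has $|E(G_1)|-k$ edges. The template of item 2 matches their terminals and its own extra nodes, using each of its owners once. In $Z_i$ there remain $|Z_i|-f_i-n_i=|Z_i|-d_i$ nodes. The templates of item 1 and the wires of item 3 finish the matching.
\end{proof}

\section{The case of diffuse lengths: the path}\label{sec:path}

\begin{thm}\label{th:diffuse}{\rm (Diffuse lengths)}
If $L$ is diffuse then it is realizable.
\end{thm}

\begin{proof}
We build a path that contains every wire in its off state, uses exactly the tokens outside $\D$, and covers all vertices that are not nodes. The only nodes it covers will be reservoir nodes. We then apply Lemma~\ref{lem:absorb}.

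Let $S^*=S\setminus(Q_1\cup Q_2)$, with a fixed sign for each token. In Steps 1--3 we do not distinguish between equal tokens of $X$ or, in the narrow case, of $S^*$. For these we check only that there are enough copies.

\medskip\noindent{\em Step 1: planting the wires.}
Place the nodes of each group at distinct random vertices of the group. Independently assign each reservoir node to $R_0$, $R_1$ or $R_2$ with probabilities $\epsilon_0$, $\epsilon_2$ and $1-\epsilon_0-\epsilon_2$.

There are $J=\lceil\log_2(1/\eta_0)\rceil$ rounds. For each wire, round and possible position of its nodes, sample an independent {\em attempt}: a random wire conditioned to avoid the pools. In each round, every wire not yet planted makes the relevant attempt. It is planted if the attempt is proper, has no crowded site, and its sites avoid the nodes, the planted wires and the other attempts made in that round. Here the sites of an attempt are its new vertices and, in the wide case, its tokens outside $X$. This is a local rule. (Formally, each wire and vertex also has an auxiliary site, lying in boundedly many sets, through which the other information is passed.)

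We claim that a wire is still unplanted after $j$ rounds with probability at most $2^{-j}+\eta_0/J$. This holds even given its next attempt and the placements in any bounded number of groups. Crowding changes these probabilities arbitrarily little when $D$ is large, so we may ignore it. Suppose the claim holds for the earlier rounds. By Lemma~\ref{lem:spread}.2, each site is a node or lies in an attempt made so far with probability $O(\delta)$. The expected number of these sites met by a fresh attempt is an $(O(1),o(1))$-statistic of mean $O(\delta)$. By Lemma~\ref{lem:local} it is less than $1/3$ with probability $1-o(1)$, and the claim follows by induction.

Close $H$ with a dummy edge, divide it into arcs of about $20/\beta$ edges, and ban one random edge in each arc. An edge of this cycle is {\em eligible} if it is not banned and meets no node or planted wire. This has probability at least $1-\beta/2$. Toss an independent coin for each edge, and {\em keep} the eligible edges whose coins show heads. Choose the biases so that every edge is kept with probability exactly
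$$q'=(1-400\delta-\epsilon_1-\eta_0)q.$$
Each coin shows tails with probability at least $\beta/2$. The wires need a proportion $400\delta+o(1)$ of each length of $X$, since an edge of $G_1$ gives 200 wires, each with two frames. So $X\setminus Q_1$ suffices for the wires and the kept edges.

The planted wires, turned off, and the kept edges divide the vertices that are not nodes into paths of bounded length, called {\em pieces}. A piece may be a single vertex. Each piece has two {\em slots}, one at each end. Let $s(u)\in\{0,1,2\}$ be the number of slots at $u$.

\medskip\noindent{\em Step 2: weights between the slots.}
For $t\in S^*$, let $\Delta(u,t)$ be the expected sum of the coefficients $c_e$ in (\ref{eq:wire}) over the dipoles of planted wires that lie on $\{u,u+t\}$ and have token $t$. The claim and Lemma~\ref{lem:spread}.2 give $\Delta(u,t)=O(\delta/p)$. Let $\pi_t=1-O(\delta)$ be one minus the expected number of uses of $t$ in planted wires. Put
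$$\lambda_t=\frac1p\Big(\pi_t+\sum_u\Delta(u,t)\Big),\qquad\omega(u,t)=\lambda_t-\Delta(u,t)=\frac{1+O(\delta)}p.$$
Then $\sum_u\omega(u,t)=\pi_t$.

Taking $\phi=1$ in (\ref{eq:wire}) shows that $\sum_{u,t}\Delta(u,t)$ is the expected number of edges of planted wires in their reference states. Since $|\D|+k$ wires have reference state on,
$$p\sum_t\lambda_t=|S^*|+400\delta|X|+2(|\D|+k)+O(\eta_0p).$$
By the choices of $k$ and $q'$, this gives
\begin{equation}\label{eq:total}
\sum_t\lambda_t+q'=1+O(\eta_0).
\end{equation}
A node has degree 2 in the reference state unless its reference wire is unplanted. So (\ref{eq:wire}) for the indicator function of $u$, together with (\ref{eq:total}), gives
\begin{equation}\label{eq:degree}
\sum_t\big(\omega(u,t)+\omega(u-t,t)\big)=\E s(u)+O(\eta_0).
\end{equation}

A {\em link} with token $t$ joins a slot at $u$ to a slot of a different piece at $u+t$. In the wide case we require that $t$ is unused. Let $N(u,t)$ be the number of these links. With probability bounded below, $u$ and $u+t$ are both one-vertex pieces and $t$ is available, so $\E N(u,t)\ge c$. Give each of these links the weight $w=\omega(u,t)/\E N(u,t)$.

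Say that an atom $(f_1,f_2,f_3,f_4)$ {\em fits} a link from $u$ to $u+t$ if the walk from $u$ with steps $f_1,f_2,t,f_3,f_4$ has four distinct interior vertices, all in $R_2$. We now fix an outcome of Step 1 with the following properties.
\begin{itemize}
\item[(A1)] The weights at every slot, and at every unused token of $S^*$ in the wide case, sum to $1+O(\eta_0)$.
\item[(A2)] For all $\psi$, with the wires in their reference states,
$$\phi(\text{planted wires})+\phi(\text{kept edges})+\sum_{\text{links}}w(e)\phi(e)=2\sum_u\phi(u)+O(\eta_0W(\psi)).$$
\item[(A3)] $R_0$ is $\epsilon_0$-sparse and has at least $c\epsilon_0\delta B$ vertices in each cluster, and $\nu*1_{R_0}=O(\epsilon_0\delta)$. The set $R_1$ is $\epsilon_2$-sparse. The unplanted wires have $\eta$-light routes and an $\eta$-sparse set of ends.
\item[(A4)] A random wire on any route is proper, with tokens in $Q_1$ and new vertices in $R_0$, with probability at least $\epsilon_0^C$. A random frame on any spelled route is proper, with atoms in $Q_2$ and new vertices in $R_2$, with probability at least $\epsilon_3^C$.
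\item[(A5)] Let $y\in\Z_p$ and $f\ne0$, and let $b$ be the sum of the first entries of $r$ or $r+1$ random atoms. With probability at least $\epsilon_2^C$, the atoms are distinct members of $Q_2$, and $y+b$, $y+f+b$ and $y+f+2b$ are distinct members of $R_1$.
\item[(A6)] Every atom of $Q_2$ fits links of total weight at least $c\delta^4p$.
\item[(A7)] The numbers of kept edges and of tokens in planted wires, and the total weight of the links, are asymptotic to their means. The same holds within each length of $X$ and, in the narrow case, of $S^*$, up to $o(1)$ times its multiplicity.
\end{itemize}

We check the means first. For (A1), ignore the restriction to different pieces, which affects weight $o(1)$. The weight at a slot of $u$ is then given by a bounded sum $F_u$, which is defined whether or not $u$ has a slot. We have $\E[s(u)F_u]=\E s(u)+O(\eta_0)$ by (\ref{eq:degree}). As $F_u$ is concentrated and $\E s(u)\ge c$, its mean is $1+O(\eta_0)$. For tokens, use $\sum_u\omega(u,t)=\pi_t$ in the same way.

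In (A2) the terms $\Delta$ cancel, so the mean of the left side is exactly $2(\sum_t\lambda_t+q')\sum_u\phi(u)$. Now use (\ref{eq:total}). The means in (A3) follow from Lemma~\ref{lem:clusters} and the claim. For (A4)--(A6), any $n\le C_1$ given vertices are all reservoir nodes with probability at least $(c\delta)^n$. In (A6), conditioning on this leaves a constant probability that the link exists.

Each of these quantities is a statistic as in Lemma~\ref{lem:typical}. The sums involving $\psi$ are of type (b). For them, give a vertex weight $O(g_\psi(u))$, a token weight $O(\sum_u|\phi(u)+\phi(u+t)|/p)$, an attempt weight $O(\sum_{\text{dipoles}}|\phi(e)|)$, and a coin showing heads weight $|\phi(e)|$. The sums $F_u$, the convolutions with $\sigma$ and the probabilities in (A4) are of type (c). The others are of type (a). In the narrow case, each variable acts within a bounded number of steps of some vertex, using polylog many lengths, and the nonzero values of $\sigma$ and $q$ have polylog reciprocals. This gives the dependence conditions, and Lemma~\ref{lem:typical} supplies the outcome.

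\medskip\noindent{\em Step 3: joining most of the pieces.}
Let $\ell=\lceil1/\eta\rceil$. Form a hypergraph whose edges are the chains of $\ell$ distinct pieces joined by $\ell-1$ links, identifying a chain with its reverse. Its weight is $1/\ell$ times the product of the weights of its links. In the wide case the links must have distinct tokens, and the hyperedge also contains these tokens and one further unused token of $S^*$, with the weight shared equally among the choices for the latter.

By (A1) the degrees are $1+O(\ell\eta_0)$, and the codegrees are $o(1)$. The chains through a link $e$ have total weight $(1-1/\ell+O(\ell\eta_0))w(e)$. By Lemma~\ref{lem:greedy}, a local rule chooses disjoint chains so that each link $e$ is used with probability between $(1-O(\eta))w(e)$ and $(1-\eta)w(e)$. Apply Lemma~\ref{lem:typical} as before, and fix an outcome in which:
\begin{itemize}
\item the set $U$ of vertices with an unused slot is $O(\eta)$-sparse;
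\item $\phi(\text{chosen links})=\sum w(e)\phi(e)+O(\eta W(\psi))$ for all $\psi$;
\item every atom of $Q_2$ fits at least $c\delta^4p$ chosen links;
\item the tokens outside $\D$ and the pools suffice, and $O(\eta p)$ of them are left unused.
\end{itemize}
Add the chosen links as edges. If the dummy edge of $H$ was kept, delete it and add its ends to $U$.

\medskip\noindent{\em Step 4: the unplanted wires.}
From now on we use Lemma~\ref{lem:disjoint}, applied to the sets of vertices and tokens chosen. Conditioning a choice on an event of probability $\theta$ multiplies the bounds of Lemma~\ref{lem:spread} by at most $1/\theta$. The tail bound of Lemma~\ref{lem:disjoint}, with Lemma~\ref{lem:cuts}, controls all loads at vertices, all counts in clusters and all sums over dipoles simultaneously.

Choose the unplanted wires at random, conditioned as in (A4). Each vertex and token is chosen $O(\eta\epsilon_0^{-C})$ times in expectation. So the wires can be chosen disjointly, using at most half of $R_0$ in each cluster, and with $\sum_{\text{dipoles}}|\phi(e)|\le\epsilon_0W(\psi)$. Call the unused vertices of $R_0$ {\em spare}, and regard them as one-vertex paths. We now have disjoint paths with ends in $U\cup R_0$. They contain every wire and cover all the vertices that are not nodes.

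\medskip\noindent{\em Step 5: putting the paths in order.}
Regard each path as an edge between the clusters of its ends. Add the edges of $G_2$, and add second copies of some edges of a spanning tree of $G_2$ so as to make all degrees even. Represent each added edge by two spare vertices of its own, one in each end cluster, joined by the odd route through that edge. There are enough spare vertices, as $\eta\ll\epsilon_0$.

An Euler tour now arranges all the paths in a cyclic order. Consecutive ends are joined either by one of these odd routes or by the even route through the centre of their common cluster. Drop one even route to get a linear order. The routes are $O(\epsilon_0)$-light. By Lemma~\ref{lem:disjoint} they can be spelled with distinct unused tokens of $Q_1$, so that the spelled routes are $\epsilon_1$-light. Here the tokens taken in Step 4 cause no difficulty: we may add to the bounds imposed in that step that each spelling meets them with probability at most $\epsilon_0$.

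\medskip\noindent{\em Step 6: the leftover tokens.}
There are $O(\epsilon_1p)$ unused tokens outside $\D\cup Q_2$. Among any $\lceil\log_2p\rceil+2$ of them, two different subsets have the same sum and sizes of the same parity. So we can divide them into signed sequences of even size $O(\log p)$ with sum zero, and one last sequence of size $O(\log p)$, the {\em tail}.

Insert each zero-sum sequence as a closed walk at a uniformly chosen spare vertex, just before the route leaving that vertex. (Exclude the final vertex of the order.) Append the tail at the end of the order. By (A3) and Chernoff's inequality, we may assume that the vertices of these walks have total load $O(\epsilon_1)$ everywhere.

These walks have to be moved into the reservoir. Suppose that the $j$th step of one goes from $y$ to $y+f$. Choose $r+1$ atoms if $j$ is odd and $r$ if $j$ is even, conditioned as in (A5), and use $f$ on the edge $\{y+b,y+f+b\}$. Travel from $y$ to $y+b$ by the first entries of the atoms, and from $y+f+b$ to $y+f$ by their other entries. For the last step of the tail, negate these other entries, so that the order finishes at $y+f+2b\in R_1$.

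Since $\epsilon_1\ll\epsilon_2$, Lemma~\ref{lem:disjoint} makes these choices disjoint. We obtain a longer sequence of disjoint paths, joined by spelled routes with boundedly many steps. These routes are $\epsilon_2$-light, and their ends lie in the $O(\epsilon_2)$-sparse set $U\cup R_0\cup R_1$. By the alternation between $r+1$ and $r$, every route that leads to one of the new edges is odd. The route following the last edge inserted at a spare vertex has the parity of the original route.

\medskip\noindent{\em Step 7: completing the path.}
Choose a frame on each of these spelled routes, conditioned as in (A4) and on avoiding the $O(\epsilon_1p)$ atoms used in Step 6. At the same time, let every atom of $Q_2$ reserve a uniformly chosen link that it fits, together with the four corresponding vertices of $R_2$. Each vertex, token and link is chosen $O(\epsilon_2\epsilon_3^{-C}+\epsilon_3\delta^{-4})$ times in expectation, so the choices can be made disjointly.

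Add the frames. For each atom of $Q_2$ that is still unused, replace its reserved link, with token $t$, by the path with steps $f_1,f_2,t,f_3,f_4$. Call the edges with steps $f_2$ and $f_3$ dipoles. They partition the four new vertices, so the replacement increases $\phi$ by twice their values. By Lemma~\ref{lem:spread} and (\ref{eq:pool}), we may assume that the dipoles of this step have
$$\sum|\phi(e)|=O(\epsilon_3\delta^{-4}W(\psi))\qquad\text{for all }\psi.$$

We now have a single path $P$ that uses exactly the tokens outside $\D$. Let $n_i$ be the number of reservoir nodes of cluster $i$ on $P$. The path misses $2|\D|$ vertices, all of them nodes, and there are $2(|\D|+k)$ nodes. Hence $\sum n_i=2k$.

\medskip\noindent{\em Step 8: absorbing.}
Let $\Gamma$ be the graph obtained from $P$ by putting every wire in its reference state. The reservoir nodes on $P$ have degree 4 in $\Gamma$ and all other vertices have degree 2, except that the two ends of $P$ have one less. So
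$$\phi(\Gamma)=2\sum_u\phi(u)+2\sum_i\psi_in_i+O(1).$$
We also compute $\phi(\Gamma)$ from its edges.

By (A2) and Step 3, the planted wires, kept edges and chosen links contribute $2\sum_u\phi(u)+O(\eta W(\psi))$. By (\ref{eq:wire}), the wires of Step 4 contribute $O(\epsilon_0W(\psi))$. The tail contributes $O(\log p)=o(W(\psi))$ for $\psi\ne0$.

Each route of Step 5, from $u$ to $v$ say, has become a path of the same parity. By Step 6, the edges of this path in odd positions are dipoles of Step 7, so (\ref{eq:frame}) applies to it. For an even route the end terms cancel, as $u$ and $v$ lie in one cluster. For the odd routes they total $O(\eta W(\psi))$, by (\ref{eq:sample}). All remaining contributions come from the dipoles of Step 7.

Comparing the two computations gives
$$\Big|\sum_i\psi_in_i\Big|=O(\epsilon_3\delta^{-4}W(\psi))\le\delta W(\psi)/4.$$
Turn on, in $P$, the wires given by Lemma~\ref{lem:absorb}. This covers each remaining vertex once and uses each pair of $\D$ once. The result is a realization of $L$.
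\end{proof}

\section{Implications for the BHR Conjecture}\label{sec:bhr}

The definition of a diffuse multiset asks for realizations on the support of $X$. We therefore apply Theorem~\ref{th:diffuse} twice, with the first application supplying this hypothesis for the second.

\begin{thm}\label{th:polylog}{\rm (Few lengths)}
If all but $o(p)$ elements of $L$ belong to a set of at most $\log^{40}p$ lengths, then $L$ is realizable.
\end{thm}

\begin{proof}
Let $E$ consist of the exceptional elements. From the others remove independent sets of size $K$ for as long as possible. Let $S$ be their union and $X$ the remainder.

Take a maximal independent set $\{b_i\}$ in $X$. It has fewer than $K$ elements. Every $a\in X$ satisfies $na=\sum n_ib_i$ for some $1\le n\le r$ and $|n_i|\le r$. By Dirichlet's theorem, some dilation makes every $b_i$ at most $2p^{1-1/K}$ in absolute value. After a further dilation by $r!$, every length of $X$ is at most
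$$2\,r!\,rKp^{1-1/K}\le pe^{-\sqrt{\log p}}.$$

If $|S|=o(p)$, then Theorem~\ref{th:short} applies to $L$. Otherwise we may assume $|S|\ge\beta p$. The multiset $S$ is narrow, and Theorem~\ref{th:short} applies to every multiset with support in $\supp(X)$. So $L$ is diffuse, and Theorem~\ref{th:diffuse} applies.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:main}]
Suppose there are counterexamples $L$ with $p\to\infty$. Let $X$ consist of the elements of multiplicity greater than $p/\log^{40}p$, and let $S$ be the rest. Then $|\supp(X)|\le\log^{40}p$ and $S$ is wide. If $|S|=o(p)$, Theorem~\ref{th:polylog} gives a contradiction. Otherwise $|S|\ge\beta p$ along a subsequence. Theorem~\ref{th:polylog} applies to every multiset with support in $\supp(X)$, so $L$ is diffuse, contradicting Theorem~\ref{th:diffuse}.
\end{proof}

The $p$ translates of a realization cover each edge of length $y$ exactly $m_y$ times. This gives the form of the result that concerns graph decompositions.

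\begin{cor}{\rm (Cyclic decompositions)}
For every prime $p\ge p_0$, every loopless circulant multigraph on $\Z_p$ of degree $2(p-1)$ decomposes into the translates of one Hamiltonian path.
\end{cor}

Thus Buratti's Conjecture has at most finitely many counterexamples. The primes between 37 and $p_0$ remain open, as does the BHR Conjecture for composite orders.

\end{document}
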